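\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{assu}[Thm]{Assumptions}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lmin}{\lambda_{\min}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Norm and large deviations at the edge for Gaussian matrices\\ with an arbitrary variance profile at critical sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a symmetric $N\times N$ matrix with independent centered Gaussian entries. Bandeira and van Handel showed that its norm is at most of order $\sigma+\sigma_*\sqrt{\log N}$, where $\sigma^2$ is the largest row variance and $\sigma_*^2$ the largest entry variance. We compute the norm, for every variance profile, up to an error $o(\sigma+\sigma_*\sqrt{\log N})$. This gives its exact leading constant for every deterministic sparsity pattern, including the critical case of degrees of order $\log N$. The answer is a variational formula, which follows from matching upper and lower large deviation bounds for the top eigenvalue. For band matrices on a $D$-dimensional torus with $\alpha\log N$ entries per row, we obtain the limit of the norm and a full large deviation principle. There are outliers for every $\alpha$ if $D\le5$, whereas they disappear at a finite value of $\alpha$ if $D\ge6$.
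\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Setting of the problem}

Let $N\ge2$ and let $S$ be a symmetric $N\times N$ matrix with nonnegative entries. We study the real symmetric random matrix $X$ whose entries $(X_{ij})_{i\le j}$ are independent centered Gaussian variables with
$$\E X_{ij}^2=(1+\delta_{ij})S_{ij}.$$
We call $S$ the \emph{profile} of $X$, and set $\sigma^2=\max_i\sum_jS_{ij}$ and $\sigma_*^2=\max_{i,j}S_{ij}$. By \cite[Theorem 1.1]{BvH},
\begin{equation}\label{eq:bvh}
\E\|X\|\le C\big(\sigma+\sigma_*\sqrt{\log N}\big)
\end{equation}
for a universal constant $C$. The order is correct as soon as polynomially many entries have a variance comparable to $\sigma_*^2$.

The bulk of the spectrum is described by the \emph{Dyson equation}
\begin{equation}\label{eq:dyson}
\frac1{m_i(z)}=z-\sum_jS_{ij}m_j(z),\qquad m_i(z)=\int\frac{\nu_i(dy)}{z-y}.
\end{equation}
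It has a unique solution of this form, and the $\nu_i$ are symmetric probability measures on $[-2\sigma,2\sigma]$ \cite[Theorem 2.1]{AEK}. We denote by $r$ the largest point of their supports.

When $\sigma_*\sqrt{\log N}\ll\sigma$, the norm sticks to the edge $r$. This can fail in the \emph{critical regime}, where the two terms of \eqref{eq:bvh} are comparable. The basic example is a graph of degree $d\asymp\log N$ with Gaussian weights. There, a local event of probability $e^{-cd}$ may well occur somewhere, and it may push an eigenvalue out of the bulk. Which events do so most cheaply depends on the geometry of the graph. To our knowledge, the limit of the norm in this regime was unknown even for the one-dimensional band matrix. We determine it for all profiles.

Our starting point is the method used by Dworaczek Guera and Memin \cite{DM} for tridiagonal matrices. They truncate the matrix so that, at speed $\log N$, its top eigenvalue is that of a small block. They then balance the cost of one block against the number of its possible positions. We carry out this scheme in a setting where the discarded entries have a norm of leading order, and where the underlying graph cannot be cut into small pieces.

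\subsection{Notation}

Products, quotients and inequalities between vectors are coordinatewise. We write $|v|$ for the Euclidean norm, $[a]$ for the diagonal matrix with diagonal $a$, and $\diag Z$ for the diagonal of $Z$, seen as a vector. The symbols $\circ$, $\preceq$ and $\|\cdot\|_F$ denote the entrywise product, the order of quadratic forms and the Frobenius norm. Scalars are identified with multiples of the identity. For a set of indices $A$, the principal submatrix is $Z|_A$, and vectors of $\R^A$ are extended by zero.

We write $T\le S$ if $T$ is symmetric and $0\le T_{ij}\le S_{ij}$, and we let $X_T$ be a Gaussian matrix with profile $T$. The profile $T_A$ and the matrix $X_{T_A}$ are obtained from $T$ and $X_T$ by erasing the entries outside $A\times A$. For a vector $u$ and a matrix $Z=Z^\top$, set
$$Q_T(u)=\langle u,Tu\rangle,\qquad \cS_T(Z)=\E[X_TZX_T]=[T\diag Z]+T\circ Z .$$

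\subsection{Main results}

\begin{assu}\label{assu}
There is a parameter $L\ge\log N$ such that $S_{ij}\le1/L$ and $\sum_jS_{ij}\le1$ for all $i,j$.
\end{assu}

This is only a normalization: any nonzero $X$ satisfies it with $L=\log N$ after division by $\sigma+\sigma_*\sqrt{\log N}$.

Let $h(y)=y-\log(1+y)$. For $\lambda>r$, $u\in\R_+^N$ and a set of indices $A$, define
\begin{equation}\label{eq:F}
H_\lambda(u)=\frac12\sum_ih\Big(\frac{u_i}{m_i(\lambda)}\Big),\quad F_\lambda(u)=H_\lambda(u)-\frac14Q_S(u),\quad
I_A(\lambda)=\inf_{u\in\R_+^A\setminus\{0\}}\ \sup_{t\ge0}F_\lambda(tu).
\end{equation}
Join $i$ and $j$ by an edge when $S_{ij}\ge L^{-4}$. Let $B_x$ be the ball of this graph with center $x$ and radius $R=\lceil(\log L)^2\rceil$. Finally, with $e^{-\infty}=0$, put
$$\Sigma(\lambda)=\sum_{x=1}^Ne^{-I_{B_x}(\lambda)},\qquad \Lambda(S)=\inf\{\lambda>r:\ \Sigma(\lambda)\le1\}.$$

\begin{Thm}[Large deviations]\label{thm:LD}
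For all $\varepsilon>0$ and $M\ge1$ there exists $L_0$ such that, under Assumptions \ref{assu} with $L\ge L_0$, for all $\lambda\in[r+\varepsilon,M]$,
$$e^{-\varepsilon L}\big(1\wedge\Sigma(\lambda)\big)-e^{-ML}\ \le\ \P\big(\lmax(X)\ge\lambda\big)\ \le\ e^{\varepsilon L}\,\Sigma(\lambda)+e^{-ML}.$$
\end{Thm}

\begin{Thm}[The norm]\label{thm:norm}
Under Assumptions \ref{assu}, both $\E\lmax(X)$ and $\E\|X\|$ equal $\Lambda(S)+o(1)$ as $L\to\infty$, uniformly in $N$ and $S$. In particular, there is a universal sequence $\varepsilon_N\to0$ such that for every nonzero profile, with $s=\sigma+\sigma_*\sqrt{\log N}$ and $L=\log N$,
$$\big|\,\E\|X\|-s\,\Lambda(S/s^2)\,\big|\le\varepsilon_N\,s .$$
\end{Thm}

\begin{Rem}
\begin{itemize}
\item Whenever \eqref{eq:bvh} has the right order, Theorem \ref{thm:norm} gives $\E\|X\|$ up to a factor $1+o(1)$. This covers standard Gaussian weights on any graph without isolated vertices, whatever its degrees. Rectangular matrices are covered by symmetric dilation.
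\item The theorem does not give the leading constant for very inhomogeneous profiles with $\E\|X\|\ll\sigma_*\sqrt{\log N}$. We do not obtain a rate for $\varepsilon_N$, and we only treat Gaussian entries.
\item For the GOE ($S_{ij}=1/N$, $L=N$), constant vectors $u$ are optimal by convexity. One finds $I_{B_x}(\lambda)=\frac N2\int_2^\lambda\sqrt{y^2-4}\,dy$, as in \cite{BDG}.
\item For $S_{ij}=\mathbf 1_{|i-j|\le1}/(4L)$ and $L=\log N$, we have $m_i=1/\lambda+o(1)$ and the logarithms in \eqref{eq:F} are negligible. Hence $\Sigma(\lambda)=N^{1-\lambda^2+o(1)}$, which is the rate found in \cite{DM} for tridiagonal matrices.
\end{itemize}
\end{Rem}

We now turn to band matrices. Fix $D\ge1$, index the matrix by $(\mathbb Z/n\mathbb Z)^D$, so that $N=n^D$, and let
\begin{equation}\label{eq:band}
S_{ij}=d^{-1}\mathbf 1_{\|i-j\|_\infty\le W},\qquad d=(2W+1)^D.
\end{equation}
Here $r=2$ and $m_i(\lambda)=m(\lambda)=(\lambda-\sqrt{\lambda^2-4})/2$. Let $k$ be the indicator function of $[-\frac12,\frac12]^D$. For $\lambda>2$ and $\alpha>0$, set
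\begin{equation}\label{eq:ID}
\cI_D(\lambda)=\inf_y\,\sup_{t\ge0}\Big\{\frac12\int h(ty)-\frac{m(\lambda)^2t^2}4\int y\,(k*y)\Big\},\qquad
\Lambda_D(\alpha)=\inf\{\lambda>2:\alpha\,\cI_D(\lambda)\ge1\}.
\end{equation}
The first infimum is over compactly supported Riemann integrable functions $y:\R^D\to\R_+$ with $\int y>0$.

\begin{Thm}[Band matrices]\label{thm:band}
The function $\cI_D$ is continuous, strictly increasing and unbounded on $(2,\infty)$, and
\begin{equation}\label{eq:edge}
\cI_D(\lambda)\asymp(\lambda-2)^{(6-D)_+/4}\qquad\text{as }\lambda\downarrow2.
\end{equation}
Let $S$ be given by \eqref{eq:band} with $d/\log N\to\alpha\in(0,\infty)$. Then $\|X\|\to\Lambda_D(\alpha)$ in probability, and $\lmax(X)$ satisfies a large deviation principle at speed $\log N$ with good rate function
$$J(\lambda)=\begin{cases}+\infty&\text{if }\lambda<\Lambda_D(\alpha),\\0&\text{if }\lambda=\Lambda_D(\alpha),\\ \alpha\,\cI_D(\lambda)-1&\text{if }\lambda>\Lambda_D(\alpha).\end{cases}$$
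In particular:
\begin{itemize}
\item if $D\le5$, then $\Lambda_D(\alpha)>2$ for all $\alpha$, and $\Lambda_D(\alpha)-2\asymp\alpha^{-4/(6-D)}$ as $\alpha\to\infty$;
\item if $D\ge6$, then $\alpha_D=1/\cI_D(2+)$ belongs to $(0,\infty)$, and $\Lambda_D(\alpha)=2$ if and only if $\alpha\ge\alpha_D$.
\end{itemize}
\end{Thm}

\subsection{Comparison with the literature}

\paragraph{Norms of inhomogeneous matrices.}
After \cite{BvH}, Lata{\l}a, van Handel and Youssef \cite{LvHY} determined $\E\|X\|$ up to a universal factor for every profile. The theory of intrinsic freeness \cite{BBvH,BCSvH} identifies the leading constant when the logarithmic term is negligible. Its recent improvement \cite{BKNPW} gives $\E\|X\|\le(1+o(1))r$ as soon as $\sigma_*\sqrt{\log N}\ll\sigma$. For doubly stochastic profiles, Altschuler, Oliveira Santos, Tikhomirov and Youssef \cite{ASTY} showed that this condition excludes outliers for all sub-Gaussian entries. They also showed that unions of cliques of size $O(\log N)$ do have outliers. In the critical regime, the error terms in all these upper bounds are comparable to the norm itself.

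\paragraph{Sparse and band matrices.}
For Erd\H os--R\'enyi graphs of degree $\asymp\log N$, outliers were located in \cite{ADK,TY}. These graphs are locally trees, and an outlier comes from one row with a large norm. Large deviations for weighted Erd\H os--R\'enyi graphs were obtained in \cite{GN} for bounded mean degree, where cliques already play a role, and in \cite{AB} for degrees $\gg\log N$.

For one-dimensional band matrices, the norm tends to $2$ if $W\gg\log N$ \cite{Sod,BvH}, and it diverges if $W\ll\log N$ \cite{BMP}. Theorem \ref{thm:band} fills the gap between these results. The dimension $6$ was identified as critical for edge statistics by Liu and Zou \cite{LZ}. The exponent $(6-D)/4$ is known in physics from non-rigorous instanton computations for related models \cite{LS}.

\paragraph{Large deviations with a variance profile.}
The functional \eqref{eq:F} is the discrete form of the one found by Ducatez, Guionnet and Husson \cite{DGH}, following \cite{GH,Hus}. They prove a large deviation principle at speed $N$ for dense matrices, when $NS$ converges uniformly to a piecewise continuous function. Theorem \ref{thm:LD} requires neither density nor regularity. It also contains the entropy of positions, which is what turns a large deviation rate into the typical value of the norm.

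\subsection{Outline of the proofs}

In \cite{DM}, as in the earlier works \cite{BC,Aug}, the entries removed by the truncation have a small norm. This is not so here, and we replace them by their mean effect. For $T\le S$ and $m=m(\lambda)$, define
\begin{equation}\label{eq:K}
K_T(\lambda)=\lambda-X_T-[(S-T)m]=[1/m+Tm]-X_T .
\end{equation}
Thus $K_S(\lambda)=\lambda-X$ and $K_0(\lambda)=[1/m]$. The upper bound is proved in three steps.
\begin{enumerate}
\item For a block $A$ with $O(L)$ indices, a negative eigenvalue of $K_{S_A}(\lambda)$ costs at least $I_A(\lambda)$ (Proposition \ref{prop:block}). We use a Gaussian version of the tilting by spherical integrals of \cite{GH,DGH}.
\item Inside a ball, only $e^{o(L)}$ such blocks have to be examined (Proposition \ref{prop:ball}). The small nets in these first two steps come from Maurey's sampling argument \cite{Pis}, and play the same role as in \cite{CD}.
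\item If no ball has an outlier, then the whole matrix has none (Proposition \ref{prop:upper}). On an expander this is false for deterministic matrices. We add the noise in small increments, a discrete form of the method of characteristics (see e.g.\ \cite{vSW}). When no ball has an outlier, the spectral projection on the outliers has a tiny diagonal. An increment is then intrinsically free on its range, in the sense of \cite{BBvH}.
\end{enumerate}
For the lower bound, we create an outlier in one block by a continuous family of tilts, with an intermediate value argument as in \cite{CDG,DGH}. We then use the independence of disjoint blocks.

\paragraph{Outline of the paper.}
Section \ref{sec:general} treats general profiles. Section \ref{sec:band} analyzes the variational problem for band matrices.

\section{Proof of Theorems \ref{thm:LD} and \ref{thm:norm}}\label{sec:general}

We work under Assumptions \ref{assu} and let $L\to\infty$. Fix $M\ge1$ and $\gamma\in(0,1)$, and take $\lambda$ in $\cD=[r+\gamma,1/\gamma]$. When a proof involves larger but bounded values of the spectral parameter, we first decrease $\gamma$ so that $\cD$ contains them. The letter $\delta$ denotes a fixed number in $(0,\gamma/2)$. We often omit $\lambda$ from the notation.

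Constants $C,c>0$ and terms $o(\cdot)$ may depend on the fixed parameters, but are uniform in all the others. We say that a random variable is $o(1)$ \emph{with overwhelming probability} (w.o.p.) if, for each fixed $\eta>0$ and $L$ large, it exceeds $\eta$ in norm with probability at most $e^{-c_\eta L^2}$. This notion is stable under maxima over $N\le e^L$ indices.

Let $w=-m'(\lambda)>0$. From \eqref{eq:dyson} and \eqref{eq:K},
\begin{equation}\label{eq:basic}
\gamma\le m\le1/\gamma,\qquad w\le m/\gamma,\qquad w/m^2=1+Sw,\qquad 1\preceq\partial_\lambda K_T(\lambda)\preceq2/\gamma^2 .
\end{equation}

\subsection{Preliminaries}

\subsubsection{Gaussian estimates}

Let $T\le S$. For any real matrix $B$,
\begin{equation}\label{eq:var}
\Var\tr(X_TB)\le2\sum_{i,j}T_{ij}B_{ij}^2,
\end{equation}
with equality if $B$ is symmetric. If $g$ is $\ell$-Lipschitz for $\|\cdot\|_F$, Gaussian concentration gives
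\begin{equation}\label{eq:conc}
\P\big(|g(X_T)-\E g(X_T)|>t\big)\le2e^{-t^2L/(4\ell^2)}.
\end{equation}
Together with \eqref{eq:bvh}, this provides a constant $C_M$, depending only on $M$, such that
\begin{equation}\label{eq:tight}
\P(\|X_T\|>C_M)\le e^{-ML}.
\end{equation}
The rows of $T$ have Euclidean norm at most $L^{-1/2}$. Bounding the $\ell^1$ norms of the rows and columns of $T\circ Z$, we get
\begin{equation}\label{eq:schur}
\|T\circ Z\|\le L^{-1/2}\|Z\|.
\end{equation}

\begin{Lem}[Intrinsic freeness]\label{lem:free}
Let $U$ be a real symmetric matrix of size $n\ge2$ with centered jointly Gaussian entries and $\|\E U^2\|\le4$. Let $\mathsf v^2$ be the supremum of $\Var\tr(UB)$ over symmetric $B$ with $\|B\|_F\le1$. For every deterministic $Z\succ0$ and $t\ge0$, with probability at least $1-e^{-t^2}$,
$$U\preceq Z^{-1}+\E[UZU]+C\big(\mathsf v^{1/2}(\log n)^{3/4}+\mathsf vt\big),$$
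where $C$ is universal.
\end{Lem}

\begin{proof}
Let $A_0$ be deterministic and symmetric. By \cite[Theorem 2.1]{BBvH}, with probability at least $1-e^{-t^2}$, the spectrum of $A_0+U$ lies within $C(\mathsf v^{1/2}\|\E U^2\|^{1/4}(\log n)^{3/4}+\mathsf vt)$ of the spectrum of its free model. By Lehner's formula (\cite{Leh}, \cite[Lemma 2.4]{BBvH}), this deterministic operator has norm
$$\max_\pm\inf_{Y\succ0}\lmax\big(\pm A_0+Y^{-1}+\E[UYU]\big).$$
For $A_0=a-Z^{-1}-\E[UZU]$ with $a\in\R$ large enough, the norm is at most $a$.
\end{proof}

\subsubsection{The truncated matrices}

For $a\in\R_+^N$ and $T\le S$, the equation $1/\mathsf n(z)=z-a-T\mathsf n(z)$ has a unique solution whose coordinates are Stieltjes transforms of compactly supported probability measures \cite[Theorem 2.1]{AEK}. We denote these measures by $\nu_i^{a,T}$.

\begin{Lem}\label{lem:dyson}
\begin{enumerate}
\item[(i)] Suppose that a vector $\tilde m>0$ and a number $z_0$ satisfy $a+1/\tilde m+T\tilde m\le z_0$. Then the $\nu_i^{a,T}$ have nonnegative moments and $\sum_{p\ge0}z_0^{-p-1}\int y^p\,d\nu_i^{a,T}\le\tilde m_i$. In particular, they are supported in $[-z_0,z_0]$.
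\item[(ii)] If $\|a\|_\infty\le C$, then $\E f(X_T+[a])_{ii}=\int f\,d\nu_i^{a,T}+o(1)$, uniformly over $1$-Lipschitz functions $f$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Iterate the map $\mathsf n\mapsto z^{-1}(1+a\mathsf n+\mathsf n\,T\mathsf n)$, starting from $0$. The iterates are polynomials in $1/z$ whose coefficients are nonnegative and increase to the moments of the $\nu_i^{a,T}$. At $z=z_0$ they stay below $\tilde m$, by induction.

(ii) Let $\operatorname{Im}z\ge2$, $\mathsf G=(z-[a]-X_T)^{-1}$ and $g=\E\diag\mathsf G$. Gaussian integration by parts gives $\E[X_T\mathsf G]=\E[\cS_T(\mathsf G)\mathsf G]$. By \eqref{eq:conc} and \eqref{eq:schur}, it follows that $(z-a-Tg)g=1+O(L^{-1/2})$. The map $g\mapsto1/(z-a-Tg)$ is $\frac14$-Lipschitz for $\|\cdot\|_\infty$ on vectors with nonpositive imaginary part. Hence $\|g-\mathsf n(z)\|_\infty=O(L^{-1/2})$.

The mean spectral measure at $i$ and the measure $\nu_i^{a,T}$ have bounded second moments, so they lie in a fixed compact set for the $1$-Wasserstein distance. On this set, the Stieltjes transform restricted to $\{\operatorname{Im}z\ge2\}$ is continuous and injective. The claim follows.
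\end{proof}

\begin{Lem}\label{lem:typical}
Let $T,T'\le S$, and let $G=(K_T\vee\delta)^{-1}$ in the sense of functional calculus. The following estimates hold w.o.p.
\begin{enumerate}
\item[(a)] $\langle b,\diag G-m\rangle=o(L)$, for any deterministic $b$ with $\|b\|_\infty\le C$ and $\|b\|_1\le CL$.
\item[(b)] $\|T'(\diag G-m)\|_\infty=o(1)$ and $\|\cS_{T'}(G)-[T'm]\|=o(1)$. The same is true with $(z-X)^{-1}$ and $m(z)$ in place of $G$ and $m$, where $z=\lambda+\mathrm i\delta$.
\item[(c)] If $T=T_A$ with $|A|\le CL$, then
$$\Delta:=\frac12\log\det(G|_A)-\frac12\sum_{i\in A}\log m_i+\frac14Q_T(m)=o(L).$$
\end{enumerate}
\end{Lem}

\begin{proof}
Take $a=(S-T)m$. For $r<z_0\le\lambda$, the vector $\tilde m=m(z_0)\ge m$ satisfies the hypothesis of Lemma \ref{lem:dyson}(i). So the $\nu_i^{a,T}$ are supported in $[-r,r]$, and $e=m-\mathsf n(\lambda)\ge0$. Subtracting the two Dyson equations gives $e=m\,\mathsf n(\lambda)\,Te\le m^2Se$. Pairing with $w/m^2$, we obtain $\langle e,1+Sw\rangle\le\langle e,Sw\rangle$. Hence $\mathsf n(\lambda)=m$.

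If $f$ is Lipschitz on $\R$, then $Y\mapsto f(Y)$ is Lipschitz for $\|\cdot\|_F$ with the same constant. Since $|b|\le C\sqrt L$, \eqref{eq:conc} and Lemma \ref{lem:dyson}(ii) give, w.o.p.,
$$\sum_ib_if(K_T)_{ii}=\sum_ib_i\int f(\lambda-y)\,\nu_i^{a,T}(dy)+o(L).$$
The choice $f(y)=1/(y\vee\delta)$ proves (a). Taking for $b$ the rows of $LT'$ and using \eqref{eq:schur} proves (b); for the resolvent, use $T=S$ and $f(y)=1/(y+\mathrm i\delta)$. For (c), take $b=\mathbf 1_A$ and $f(y)=\log(y\vee\delta)$, and use the identity
$$\sum_{i\in A}\int\log(z-y)\,\nu_i^{a,T}(dy)=-\sum_{i\in A}\log\mathsf n_i(z)+\frac12Q_T(\mathsf n(z)),\qquad z>r.$$
It holds because both sides have derivative $\sum_{i\in A}\mathsf n_i(z)$, and their difference vanishes at infinity.
\end{proof}

The next identity is used for both bounds. Let $T=T_A$ and $u\in\R_+^A$. Let $\pi_u$ be the law $\mathcal N(0,[m+u]|_A)$, and let $b=\nabla H(u)=\frac12(\frac1m-\frac1{m+u})$. For $\phi\in\R^A$, set
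$$\cL(\phi)=e^{\frac12\langle\phi,X_T\phi\rangle-\frac14Q_T(\phi^2)},\qquad
\Psi_u(\phi)=H(u)+\langle b,\phi^2-m-u\rangle-\tfrac14Q_T(\phi^2-m).$$
By \eqref{eq:var}, $\E\cL(\phi)=1$. More precisely, $\cL(\phi)$ is the density of the law of $X_T+T\circ\phi\phi^\top$ with respect to the law of $X_T$.

\begin{Lem}\label{lem:identity}
If $K_T\succeq\delta$, then $\cL(\phi)\,\pi_u(d\phi)=e^{\Delta+\Psi_u(\phi)}\,\mathcal N(0,G|_A)(d\phi)$.
\end{Lem}

\begin{proof}
We have $d\pi_u/d\pi_0=\exp(H(u)+\langle b,\phi^2-m-u\rangle)$. By \eqref{eq:K},
$$\log\cL(\phi)-\tfrac12\langle\phi^2,1/m\rangle=-\tfrac12\langle\phi,K_T\phi\rangle-\tfrac14Q_T(\phi^2-m)+\tfrac14Q_T(m).$$
The Gaussian normalizing constants give the two remaining terms of $\Delta$.
\end{proof}

\subsubsection{The variational problem}

For $u\in\R_+^N\setminus\{0\}$, write $y=u/m$ and
$$\chi_u(t)=\sum_i\frac{y_i^2}{1+ty_i}-Q_S(u),\qquad\Theta(u)=\sum_i\frac{y_i^3}{(1+y_i)^2}.$$
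Then $\frac d{dt}F(tu)=\frac t2\chi_u(t)$, and $\chi_u$ is strictly decreasing. Thus $F(u)=\sup_tF(tu)$ when $\chi_u(1)=0$. Also, if $F(t_1u)<0$, the supremum is attained on $[0,t_1]$.

\begin{Lem}\label{lem:var}
There are $C,c>0$, depending only on $\gamma$, such that the following hold.
\begin{enumerate}
\item[(i)] If $\|y\|_\infty\le\gamma^2$, then $\chi_u(1)>0$. If $\chi_u(1)\ge0$, then $F(u)\ge\Theta(u)/12$.
\item[(ii)] We have $I_A\ge cL$. If $I_A<\infty$, there is $u\in\R_+^A$ such that
$$F(u)=\sup_tF(tu)=I_A,\qquad\|u\|_1\le CI_A,\qquad F(3u)\le-3I_A.$$
\item[(iii)] For $\lambda'\ge\lambda$, we have $I_A(\lambda')\ge(\lambda'/\lambda)I_A(\lambda)$. If moreover $\lambda'-\lambda\le c$, then $I_A(\lambda')\le(1+C(\lambda'-\lambda))I_A(\lambda)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) The Schur test and \eqref{eq:basic} give
$$Q_S(u)\le\sum_iu_i^2\frac{(Sw)_i}{w_i}=\sum_iy_i^2\Big(1-\frac{m_i^2}{w_i}\Big)\le(1-\gamma^2)|y|^2.$$
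This proves the first claim, and shows that $\chi_u(0)>0$ for all $u$. The second claim follows by integrating against $\frac t2\,dt$ on $[0,1]$ the identity
\begin{equation}\label{eq:chi}
\chi_u(t)-\chi_u(1)=(1-t)\sum_i\frac{y_i^3}{(1+ty_i)(1+y_i)}.
\end{equation}

(ii) Assume $I_A<\infty$. The function $u\mapsto\sup_tF(tu)$ is lower semicontinuous and invariant under scaling, so it has a minimizer. It is finite exactly when $Q_S(u)>0$. In that case it equals $F(t(u)u)$, where the zero $t(u)$ of $\chi_u$ is smooth in $u$. Scale the minimizer so that $\chi_u(1)=0$. Then $\partial_iF(u)=0$ whenever $u_i>0$, that is,
\begin{equation}\label{eq:EL}
\frac{y_i}{1+y_i}=m_i(Su)_i .
\end{equation}
Hence $u_i/m_i^2-(Su)_i\le m_i^{-1}y_i^2/(1+y_i)$ for all $i$. Pair this with $w$, and use \eqref{eq:basic} and Cauchy--Schwarz:
$$\|u\|_1\le\gamma^{-1}\sum_i\frac{y_i^2}{1+y_i}\le\gamma^{-3/2}\|u\|_1^{1/2}\Theta(u)^{1/2}.$$
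By (i), $\|u\|_1\le12\gamma^{-3}I_A$. Also by (i), some $y_i$ exceeds $\gamma^2$. For this index, \eqref{eq:EL} gives $\gamma^2/2\le\|u\|_1/(\gamma L)$, so $I_A\ge cL$.

Finally, $t/(1+ty_i)$ is increasing in $t$. Thus \eqref{eq:chi} yields $\frac d{dt}F(tu)\le\frac{1-t}2\Theta(u)$ for all $t\ge0$. This gives $F(u)\le\Theta(u)/4$ and $F(3u)\le-3\Theta(u)/4\le-3I_A$.

(iii) The vector $\lambda m=1+m\,Sm$ is nonincreasing in $\lambda$, and $h(\theta y)\ge\theta h(y)$ for $\theta\ge1$. Hence $F_{\lambda'}\ge(\lambda'/\lambda)F_\lambda$. Next, $h$ is $1$-Lipschitz and $\partial_\lambda(1/m)\le2/\gamma^2$. For $u$ as in (ii) and $t\le3$, we get $F_{\lambda'}(tu)\le F_\lambda(tu)+C(\lambda'-\lambda)I_A(\lambda)$. The right side is negative at $t=3$ when $\lambda'-\lambda\le c$, which proves the last claim.
\end{proof}

\subsection{Large deviation upper bound}

\subsubsection{Upper bound: one block}

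\begin{Prop}\label{prop:block}
Fix $\kappa\ge1$. If $T=T_A\le S$ and $|A|\le\kappa L$, then
$$\P\big(K_T(\lambda)\not\succeq0\big)\le\exp\big(-(I_A(\lambda)\wedge ML)+o(L)\big).$$
\end{Prop}

\begin{proof}
We may assume $A\ne\emptyset$. If $\|X_T\|\le C_M$, then $K_T(\lambda+C_M+4)\succeq1$. If in addition $K_T(\lambda)\not\succeq0$, then by \eqref{eq:basic}, $\lmin(K_T(\lambda'))\in[\delta,2\delta]$ for some $\lambda'$ in a grid of $[\lambda,\lambda+C_M+4]$ of bounded size. As $I_A$ is nondecreasing and $\delta$ is arbitrary, it is enough to prove that, for all $\lambda\in\cD$,
\begin{equation}\label{eq:window}
\P\big(\lmin(K_T)\in[\delta,2\delta]\big)\le\exp\big(-(I_A\wedge ML)+2t_0^2\delta L+o(L)\big),\qquad t_0=\frac{12M+2\kappa}\gamma .
\end{equation}

\emph{Step 1: a net.} Let $\psi$ be a probability vector on $A$, and let $\hat\psi$ be the empirical measure of $\lceil\delta^{-2}\log(4|A|)\rceil$ independent samples from $\psi$. The entries of $LT$ lie in $[0,1]$. By Hoeffding's inequality, $\|LT(\psi-\hat\psi)\|_\infty\le\delta$ with positive probability. So the simplex on $A$ is covered by $e^{O(\log^2L)}$ compact convex sets of the form
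$$\mathcal C=\{\psi:\|LT(\psi-\hat\psi)\|_\infty\le\delta\}.$$
On each of them, $Q_T$ oscillates by at most $4\delta/L$.

\emph{Step 2: choice of the tilt.} Fix $\mathcal C$. For $t>0$, let $\psi_t$ minimize $H(t\psi)$ over $\mathcal C$. By strict convexity it is unique, hence continuous in $t$. We claim that there is $t\le t_0L$ such that $u=t\psi_t$ satisfies $F(u)\ge I_A\wedge ML$.

By Lemma \ref{lem:var}(i), $\chi_{t\psi_t}(1)>0$ for small $t$. If this quantity vanishes at some $t\le t_0L$, then $F(t\psi_t)\ge I_A$. Otherwise take $t=t_0L$. Since $y^3/(1+y)^2\ge y-2$, the same lemma gives $F(u)\ge(\gamma t_0-2\kappa)L/12=ML$. This proves the claim. By minimality, $b=\nabla H(u)$ satisfies
\begin{equation}\label{eq:opt}
\langle b,t\psi-u\rangle\ge0\qquad\text{for all }\psi\in\mathcal C.
\end{equation}

\emph{Step 3: Markov's inequality.} The variable $\mathcal Z=\int\cL\,d\pi_u$ has mean $1$. Suppose that $\lmin(K_T)\in[\delta,2\delta]$, with unit eigenvector $v$. Outside $A$, the matrix $K_T$ equals $[1/m]\succeq\gamma$, so $v$ is supported on $A$. Suppose that $v^2\in\mathcal C$.

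Let $\phi\sim\mathcal N(\sqrt t\,v,G|_A)$. Its relative entropy with respect to $\mathcal N(0,G|_A)$ is $\frac t2\langle v,K_Tv\rangle\le t\delta$. By Lemma \ref{lem:identity} and Jensen's inequality,
$$\log\mathcal Z\ge\Delta+\E_\phi\Psi_u(\phi)-t\delta .$$
With $g=\diag G$, we have $\E_\phi\phi^2=g+tv^2$ on $A$, and
$$\E_\phi Q_T(\phi^2-m)=Q_T(g-m+tv^2)+2\sum_{i,j}T_{ij}G_{ij}^2+4t\langle v,(T\circ G)v\rangle .$$
The last two terms are $O(\sqrt L)$, by $\|G\|\le1/\delta$, $|A|\le\kappa L$ and \eqref{eq:schur}. By Lemma \ref{lem:typical}, w.o.p.\ the first term is $t^2Q_T(v^2)+o(L)$, while $\Delta$ and $\langle b,g-m\rangle$ are $o(L)$. Using \eqref{eq:opt} and $Q_T(u)\le Q_S(u)$, we obtain
$$\log\mathcal Z\ge H(u)-\tfrac14t^2Q_T(v^2)-t\delta-o(L)\ge F(u)-2t_0^2\delta L-o(L).$$
Markov's inequality and a union bound over $\mathcal C$ give \eqref{eq:window}.
\end{proof}

\subsubsection{Upper bound: one ball}

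\begin{Prop}\label{prop:ball}
If $T=T_B\le S$ and $\log|B|\le L^{1/4}$, then
$$\P\big(K_T(\lambda+2\delta)\not\succeq0\big)\le\exp\big(-(I_B(\lambda)\wedge ML)+o(L)\big).$$
\end{Prop}

\begin{proof}
Outside $B$, the matrix $K_T$ is diagonal and positive, so we restrict all matrices to $B$. By Proposition \ref{prop:block} we may assume $|B|\ge2$. Let $\theta=\delta^2/(64M)$. Let $\mathcal A$ be the family of sets $A=\{i:L(T\hat\psi)_i\ge\theta\}$, where $\hat\psi$ is the empirical measure of $\lceil\theta^{-2}\rceil$ points of $B$. Then $|\mathcal A|\le e^{o(L)}$ and $|A|\le L/\theta$.

Let $v$ be a unit vector, and sample these points from $\psi=v^2$. Then $\E\sum_i\psi_i|(LT(\psi-\hat\psi))_i|\le\theta$. So there is $A\in\mathcal A$ with
$$Q_{T-T_A}(v^2)\le2\sum_{i\notin A}\psi_i(T\psi)_i\le4\theta/L .$$
In other words, the unit sphere is covered by the sets $\mathcal V_A=\{v:|v|=1,\ Q_{T-T_A}(v^2)\le4\theta/L\}$.

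Fix $A\in\mathcal A$ and write $X_T=X_{T_A}+U$. Evaluate $K$ and $m$ at $\lambda+\delta$. By Proposition \ref{prop:block}, \eqref{eq:basic} and $I_A\ge I_B$, we have $K_{T_A}\succeq\delta$ outside an event whose probability obeys the announced bound. With $Z=K_{T_A}^{-1}$, Lemma \ref{lem:typical}(b) then gives, w.o.p.,
\begin{equation}\label{eq:split}
-K_T=U-Z^{-1}-[(T-T_A)m]=U-Z^{-1}-\cS_{T-T_A}(Z)+o(1).
\end{equation}
Condition on such a value of $X_{T_A}$. Lemma \ref{lem:free} applies to $U$ with $\mathsf v^2\le2/L$ and $\log n\le L^{1/4}$. Integrating in $t$ shows that $\E_U\lmax(-K_T)\le o(1)$.

For $v\in\mathcal V_A$, the variance of $\langle v,Uv\rangle$ is at most $8\theta/L$. By the Borell--TIS inequality,
$$\P_U\Big(\sup_{v\in\mathcal V_A}\langle v,-K_Tv\rangle>\delta\Big)\le e^{-\delta^2L/(64\theta)}=e^{-ML}.$$
After a union bound over $\mathcal A$, we get $K_T(\lambda+\delta)\succeq-\delta$ with the required probability. This implies $K_T(\lambda+2\delta)\succeq0$.
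\end{proof}

\subsubsection{Upper bound: the whole matrix}

The graph defining $B_x$ has degrees at most $L^4$. Hence $\log|B_x|=O(\log^3L)$, and Proposition \ref{prop:ball} applies to these balls.

\begin{Prop}\label{prop:upper}
We have
$$\P\big(\lmax(X)\ge\lambda+7\delta\big)\le e^{o(L)}\sum_x\exp\big(-(I_{B_x}(\lambda)\wedge ML)\big).$$
\end{Prop}

\begin{proof}
Call an event \emph{negligible} if its probability obeys this bound. Events of probability $O(e^{-ML})$ are negligible. Let $S'_{ij}=S_{ij}\mathbf 1_{S_{ij}\ge L^{-4}}$ and $\eta=\gamma\delta/4$. Fix $\tau$, the inverse of an integer, so small that
\begin{equation}\label{eq:tau}
\sqrt\tau\,C_M+\frac\tau{\eta\gamma^2}\le\frac{\eta\delta}2 .
\end{equation}
Let $U_1,\dots,U_{1/\tau}$ be independent with profile $S'$, and realize $X_{j\tau S'}=\sqrt\tau(U_1+\dots+U_j)$. Set $K_j=K_{j\tau S'}(\lambda+4\delta)$ and $\Gamma=[S'm(\lambda+4\delta)]$. Then
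$$K_0\succeq0,\qquad K_{j+1}=K_j+\tau\Gamma-\sqrt\tau\,U_{j+1},\qquad0\preceq\Gamma\preceq1/\gamma .$$
We prove by induction that $K_j\succeq-j\tau\delta$ outside a negligible event. Note that the number of steps does not depend on $L$. Let $P$ be the spectral projection of $K_j$ on $(-\infty,\delta]$. Let $P^\perp=1-P$ and $G=(K_j\vee\delta)^{-1}$.

\emph{Step 1: $P$ has a small diagonal.} By \eqref{eq:K}, $K_T|_B\succeq K_{T_B}|_B$ for all $T$ and $B$. Thus, by Proposition \ref{prop:ball}, \eqref{eq:basic} and \eqref{eq:tight}, outside a negligible event we have $\|K_j\|\le C$ and $K_j|_{B_x}\succeq2\delta$ for all $x$. The vector $(C-K_j)^Re_x$ only involves entries in $B_x$. Therefore
$$(C-\delta)^{2R}P_{xx}\le|(C-K_j)^Re_x|^2=|(C-K_j|_{B_x})^Re_x|^2\le(C-2\delta)^{2R}.$$
This is a polynomial form of the Combes--Thomas estimate \cite{CT}. It gives $\rho:=\max_xP_{xx}\le e^{-cR}\le L^{-8}$.

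\emph{Step 2: one increment.} Condition on a value of $K_j$ that satisfies Step 1, the induction hypothesis, and the estimate $\cS_{S'}(G)=\Gamma+o(1)$ of Lemma \ref{lem:typical}(b). Let $U=U_{j+1}$ and $\tilde U=U-P^\perp UP^\perp$.

For symmetric $B$, we have $\tr(\tilde UB)=\tr(UPB')$ with $B'=B(1+P^\perp)$. Moreover $(PB')_{il}^2\le\rho|B'e_l|^2$. By \eqref{eq:var}, the parameter $\mathsf v^2$ of $\tilde U$ is at most $8\rho$. So the error in Lemma \ref{lem:free}, with $n=N$ and $t=L$, is $o(1)$.

Since $P\tilde U=PU$ and $P^\perp\tilde U=P^\perp UP$, for any $Z$ commuting with $P$,
$$\E[\tilde UZ\tilde U]=\cS_{S'}(ZP)+P\,\cS_{S'}(ZP^\perp)\,P .$$
Here $\|\cS_{S'}(P)\|\le2\rho$, and in particular $\|\E\tilde U^2\|\le4$. Apply Lemma \ref{lem:free} to $\sqrt\tau\,\tilde U$ and $Z=(1+\eta)GP^\perp+(\eta\tau)^{-1}P$. As $\cS_{S'}(GP^\perp)\preceq\cS_{S'}(G)$, we obtain, with probability at least $1-e^{-L^2}$,
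$$\sqrt\tau\,\tilde U\preceq\frac{K_jP^\perp}{1+\eta}+\eta\tau P+\tau(1+\eta)P\Gamma P+o(1)\preceq\frac{K_jP^\perp}{1+\eta}+\tau P\Gamma P+\frac{2\eta\tau}\gamma+o(1).$$
We combine this with three further inequalities:
$$K_j+j\tau\delta\succeq K_jP^\perp\succeq\delta P^\perp,\qquad\Gamma-P\Gamma P\succeq-\eta P-\frac{P^\perp}{\eta\gamma^2},\qquad P^\perp UP^\perp\preceq C_MP^\perp .$$
The first follows from the induction hypothesis, the second from Cauchy--Schwarz, and the third holds outside a negligible event. By \eqref{eq:tau},
$$K_{j+1}+j\tau\delta\succeq\Big(\frac{\eta\delta}2-\sqrt\tau\,C_M-\frac\tau{\eta\gamma^2}\Big)P^\perp-\frac{3\eta\tau}\gamma-o(1)\succeq-\tau\delta .$$
This completes the induction.

\emph{Step 3: the small variances.} Outside a negligible event we now have $K_{S'}(\lambda+4\delta)\succeq-\delta$, hence $K_{S'}(\lambda+6\delta)\succeq\delta$. Let $Z$ be the inverse of the latter matrix, and let $U=X-X_{S'}$. As in \eqref{eq:split}, w.o.p.,
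$$X-(\lambda+6\delta)=U-Z^{-1}-\cS_{S-S'}(Z)+o(1).$$
The matrix $U$ is independent of $Z$ and has $\mathsf v^2\le2L^{-4}$. Lemma \ref{lem:free} with $t=L$ gives $\lmax(X)\le\lambda+6\delta+o(1)$ outside a negligible event.
\end{proof}

\subsection{Lower bound}

For a set $A$ and $\lambda'>r$, consider the event
$$E(A,\lambda')=\big\{\lmin(K_{S_A}(\lambda'))\in[\delta,2\delta]\big\}.$$
It only depends on $X|_A$. We bound its probability from below, and then show that it is likely to produce an eigenvalue of $X$.

\begin{Lem}\label{lem:create}
Fix $\kappa\ge1$ and set $\lambda_0=\lambda+C_M+8\kappa+3$. Let $|A|\le\kappa L$, and let $u\in\R_+^A$ satisfy $\|u\|_1\le\kappa L$ and $F_\lambda(u)\le-L/\kappa$. For every small fixed $\delta$, there is a deterministic $\lambda'\in[\lambda,\lambda_0]$ such that
$$\P\big(E(A,\lambda')\big)\ge\exp\Big(-\max_{0\le t\le1}F_\lambda(tu)-o(L)\Big).$$
\end{Lem}

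\begin{proof}
Let $T=S_A$. For $s\in[0,1]$, let $u_s=0$ and let $\lambda_s$ decrease linearly from $\lambda_0$ to $\lambda$. For $s\in[1,2]$, let $\lambda_s=\lambda$ and $u_s=(s-1)u$. Let $\xi$ be a standard Gaussian vector in $\R^A$, independent of $X$, and set
$$\phi_s=\sqrt{m(\lambda_s)+u_s}\;\xi,\qquad K^{(s)}=K_T(\lambda_s)-T\circ\phi_s\phi_s^\top .$$
Below, $m$, $F$, $\Psi$ and $\Delta$ are evaluated at $\lambda_s$.

\emph{Step 1: a good event for $\xi$.} Suppose that
\begin{equation}\label{eq:xi}
\sum_{i\in A}(1+u_i)\xi_i^2\le8\kappa L .
\end{equation}
Then $|\phi_s|^2\le CL$ and $|\phi_s-\phi_{s'}|^2\le C|s-s'|L$. Since $\|T\circ Y\|\le\|Y\|_F/L$, we get $\|K^{(s)}-K^{(s')}\|\le C|s-s'|^{1/2}$. Choose a grid of $[0,2]$ of bounded size, containing $0$ and $2$, such that this bound is at most $\delta$ for consecutive points. Let $\Omega$ be the event that \eqref{eq:xi} holds and that $|\Psi_{u_s}(\phi_s)-F(u_s)|\le L^{7/8}$ for all $s$ in the grid.

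We claim that $\P(\Omega)\ge e^{-o(L)}$. Condition on $\xi_i^2\in[1,1+1/L]$ for the at most $\kappa\sqrt L$ indices with $u_i>\sqrt L$. This event has probability at least $e^{-C\sqrt L\log L}$. Given it, \eqref{eq:xi} has probability at least $1/2$ by Markov's inequality. With $\zeta=\phi_s^2-m-u_s\in\R^A$ and $b=\nabla H(u_s)$,
$$\Psi_{u_s}(\phi_s)-F(u_s)=\langle b-\tfrac12Tu_s,\zeta\rangle-\tfrac14\langle\zeta,T\zeta\rangle,$$
and $b-\frac12Tu_s$ has bounded coordinates. The conditioned coordinates of $\zeta$ have total $\ell^1$ norm $O(1)$. The others are independent and centered, with $\sum\|\zeta_i\|_{L^2}\le CL$ and $\sum\|\zeta_i\|_{L^2}^2\le CL^{3/2}$. In particular $\|(T\zeta)_i\|_{L^2}\le CL^{-1/4}$. So both terms above have conditional $L^1$ norm $O(L^{3/4})$, and the claim follows.

\emph{Step 2: change of measure.} Fix $\eta\in(0,1/(4\kappa))$. For $s$ in the grid and an interval $\mathcal J\subset[\delta,\infty)$,
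\begin{align}
\P\big(\Omega,\ \lmin(K^{(s)})\in\mathcal J\big)&=\E\big[\mathbf 1_{\lmin(K_T(\lambda_s))\in\mathcal J}\,\mathbf 1_\Omega\,\cL(\phi_s)\big]\nonumber\\
&\le e^{F(u_s)+2\eta L}\,\P\big(\lmin(K_T(\lambda_s))\in\mathcal J\big)+e^{-cL^2}.\label{eq:com}
\end{align}
Indeed, on $\{|\Delta|\le\eta L\}$ we integrate over $\phi_s\sim\pi_{u_s}$ using Lemma \ref{lem:identity}. On the complement we use Cauchy--Schwarz, Lemma \ref{lem:typical}(c), and the bound $\E_X\cL(\phi_s)^2=e^{Q_T(\phi_s^2)/2}\le e^{CL}$, valid on $\Omega$.

\emph{Step 3: crossing the window.} On $\Omega\cap\{\|X_T\|\le C_M\}$ we have $K^{(0)}\succeq2$, because $m(\lambda_0)\le1$. On the other hand, \eqref{eq:com} with $s=2$ and $F(u)\le-L/\kappa$ give $\P(\Omega,K^{(2)}\succeq\delta)=o(\P(\Omega))$.

So, with probability at least $\P(\Omega)/2$, the event $\Omega$ holds and $\lmin(K^{(s)})\in[\delta,2\delta]$ for some $s$ in the grid. For some deterministic $s$, this has probability at least $e^{-o(L)}$. We apply \eqref{eq:com} to this $s$ with $\mathcal J=[\delta,2\delta]$, and take $\lambda'=\lambda_s$. Since $\eta$ is arbitrary, the lemma follows.
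\end{proof}

\begin{Lem}\label{lem:lift}
For every set $A$ and every $\lambda'\in\cD$,
$$\P\big(E(A,\lambda'),\ \lmax(X)\ge\lambda'-16\delta/\gamma^2\big)\ge\frac{\gamma^2}{16}\,\P\big(E(A,\lambda')\big)-e^{-cL^2}.$$
\end{Lem}

\begin{proof}
Let $T=S_A$, $X=X_T+U$, $z=\lambda'+\mathrm i\delta$ and $\mathsf G=(z-X)^{-1}$. Define $K_T(z)$ by \eqref{eq:K} with $m=m(z)$. Integration by parts in $U$ gives
$$1=(z-X_T)\E_U\mathsf G-\E_U[\cS_{S-T}(\mathsf G)\mathsf G]=K_T(z)\,\E_U\mathsf G-\E_U\big[\big(\cS_{S-T}(\mathsf G)-[(S-T)m(z)]\big)\mathsf G\big].$$
The matrix inside the last expectation is bounded, and it is $o(1)$ w.o.p.\ by Lemma \ref{lem:typical}(b). By Markov's inequality, the last term has norm at most $1/2$ for $X_T$ outside a set of probability $e^{-cL^2}$.

We have $\|K_T(z)-K_T(\lambda')\|\le2\delta/\gamma^2$. So on $E(A,\lambda')$ there is a unit vector $v$ with $|v^\top K_T(z)|\le4\delta/\gamma^2$. Multiplying the identity by $v^\top$ on the left gives $\E_U[\delta\|\mathsf G\|]\ge\gamma^2/8$. Since $\delta\|\mathsf G\|\le1$, the event $\delta\|\mathsf G\|\ge\gamma^2/16$ has conditional probability at least $\gamma^2/16$. On this event, $X$ has an eigenvalue within $16\delta/\gamma^2$ of $\lambda'$.
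\end{proof}

\begin{Prop}\label{prop:lower}
For every fixed $\eta>0$,
$$\P\big(\lmax(X)\ge\lambda-\eta\big)\ge e^{-o(L)}\Big(1\wedge\sum_{x:\,I_{B_x}(\lambda)\le ML}e^{-I_{B_x}(\lambda)}\Big).$$
\end{Prop}

\begin{proof}
Fix $\varepsilon>0$. Let $x$ satisfy $I_{B_x}\le ML$, and let $u$ be given by Lemma \ref{lem:var}(ii), so that $\|u\|_1\le CL$. For $\theta>0$, the set $A_x=\{i:u_i\ge\theta\}\subset B_x$ has at most $CL/\theta$ elements. For $t\le3$,
$$F(tu\mathbf 1_{A_x})\le F(tu)+\tfrac12t^2\theta\|u\|_1\le F(tu)+C\theta L .$$
Recall that $F(3u)\le-cL$. For a small fixed $\theta$, Lemma \ref{lem:create} therefore applies to $3u\mathbf 1_{A_x}$, with a fixed $\kappa$. We choose $\delta$ last, with $16\delta/\gamma^2\le\eta$. This produces events $E_x=E(A_x,\lambda_x)$, with $\lambda_x\ge\lambda$, such that $\P(E_x)\ge e^{-I_{B_x}-\varepsilon L}$. By Lemma \ref{lem:lift}, the event $\mathcal T=\{\lmax(X)\ge\lambda-\eta\}$ satisfies $\P(E_x\cap\mathcal T)\ge c\,\P(E_x)$.

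Each ball $B_x$ meets at most $e^{o(L)}$ others. By greedy coloring, we can select a set $\mathcal X$ of such centers whose balls are disjoint, and which carries a fraction $e^{-o(L)}$ of the sum in the statement. The events $(E_x)_{x\in\mathcal X}$ are independent. Let $Y=\sum_{x\in\mathcal X}\mathbf 1_{E_x}$ and $p=\E Y$. By Cauchy--Schwarz,
$$c^2p^2\le\E[Y\mathbf 1_{\mathcal T}]^2\le\P(\mathcal T)\,(p+p^2).$$
Thus $\P(\mathcal T)\ge\frac{c^2}2(1\wedge p)$. Since $\varepsilon$ is arbitrary, the result follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:LD}]
Take $\eta>0$ small. Apply Proposition \ref{prop:upper} at $\lambda-\eta$ with $7\delta=\eta$, and Proposition \ref{prop:lower} at $\lambda+\eta$, both with $2M+4$ in place of $M$. By Lemma \ref{lem:var}(iii), a shift by $\eta$ changes $I_{B_x}\wedge(2M+4)L$ by at most $C\eta L$, where $C$ does not depend on $\eta$. Since $N\le e^L$, the indices with $I_{B_x}(\lambda)>(M+1)L$ contribute at most $e^{-ML}$ to $\Sigma(\lambda)$. Both bounds follow once $C\eta<(\varepsilon\wedge1)/2$.
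\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Write $\Lambda=\Lambda(S)$. By Lemma \ref{lem:var}, $\Sigma$ is nonincreasing, and $I_{B_x}(\lambda)\ge c\lambda L$ for $\lambda\ge3$. So $\Lambda$ is bounded by a universal constant. Fix $\varepsilon>0$.

We have $\Sigma(\Lambda+\varepsilon)\le1$. Lemma \ref{lem:var}(ii) and (iii) then give $\Sigma(\Lambda+2\varepsilon)\le e^{-cL}$. By Theorem \ref{thm:LD} and \eqref{eq:conc}, $\E\lmax(X)\le\Lambda+2\varepsilon+o(1)$.

If $\Lambda\ge r+2\varepsilon$, then $\Sigma(\Lambda-\varepsilon)>1$, so $\P(\lmax(X)\ge\Lambda-\varepsilon)\ge e^{-o(L)}$. By \eqref{eq:conc}, this forces $\E\lmax(X)\ge\Lambda-\varepsilon-o(1)$.

To cover the case $\Lambda<r+2\varepsilon$, we show that $r\le\E\lmax(X)+o(1)$. Let $\lambda=\E\lmax(X)+2\delta$ and $z=\lambda+\mathrm i\delta^3$. With probability $1-o(1)$, the spectrum of $\lambda-X$ lies in $[\delta,C]$. By Lemma \ref{lem:dyson}(ii), $\tilde m=\operatorname{Re}m(z)\ge c$ and $|\operatorname{Im}m(z)|\le2\delta$ coordinatewise, with $C,c$ universal. The real part of \eqref{eq:dyson} gives $1/\tilde m+S\tilde m\le\lambda+C\delta^2$. By Lemma \ref{lem:dyson}(i), $r\le\lambda+C\delta^2$, and $\delta$ is arbitrary.

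Finally, $\|X\|=\lmax(X)\vee\lmax(-X)$. These two variables have the same law and concentrate by \eqref{eq:conc}. Hence $\E\|X\|=\E\lmax(X)+o(1)$.
\end{proof}

\section{Band matrices: proof of Theorem \ref{thm:band}}\label{sec:band}

Let $S$ be given by \eqref{eq:band}, with $d/\log N\to\alpha$. The quantities $I_A(\lambda)$ are invariant under $(S,\lambda)\mapsto(s^2S,s\lambda)$. So the results of Section \ref{sec:general} apply with $L=d\vee\log N$, after multiplying $X$ by $\sqrt{d/L}\asymp1$. By translation invariance, $i_N(\lambda)=I_{B_x}(\lambda)/d$ does not depend on $x$. Since $RW=o(n)$, we may regard $B_0$ as a cube in $\mathbb Z^D$. With $m=m(\lambda)$,
\begin{equation}\label{eq:Fband}
F_\lambda(my)=\frac12\sum_ih(y_i)-\frac{m^2}{4d}\sum_{\|i-j\|_\infty\le W}y_iy_j .
\end{equation}

\begin{Lem}\label{lem:limit}
For $\lambda>2$, we have $i_N(\lambda)\to\cI_D(\lambda)$. The limit is continuous, strictly increasing and unbounded.
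\end{Lem}

\begin{proof}
Let $y$ be admissible in \eqref{eq:ID}, and set $y_i=y(i/(2W+1))$. This vector is supported in $B_0$ for large $N$. By Riemann sums, $F_\lambda(tmy)/d$ converges to the expression in braces in \eqref{eq:ID}, locally uniformly in $t$. That expression is negative for large $t$, so the suprema converge too. Hence $\limsup i_N(\lambda)\le\cI_D(\lambda)<\infty$.

Conversely, extend a vector $(y_i)$ to a step function $y$ on cubes of side $\ell=1/(2W+2)$. If $\|i-j\|_\infty\le W$, any two points of the corresponding cubes are at sup-distance at most $1/2$. By \eqref{eq:Fband},
$$\ell^DF_\lambda(tmy)\ge\frac12\int h(ty)-\frac{m^2t^2}{4d\ell^D}\int y\,(k*y).$$
Since $d\ell^D\to1$ and $m$ is strictly decreasing, $\liminf i_N(\lambda)\ge\cI_D(\lambda')$ for all $\lambda'\in(2,\lambda)$.

By Lemma \ref{lem:var}(iii), the $i_N$ are locally uniformly Lipschitz. The two bounds then show that the nondecreasing function $\cI_D$ has no jump, and that it is their limit. It is positive by Lemma \ref{lem:var}(ii), and $\cI_D(\lambda)/\lambda$ is nondecreasing by Lemma \ref{lem:var}(iii).
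\end{proof}

\begin{Lem}\label{lem:edge}
The estimate \eqref{eq:edge} holds.
\end{Lem}

\begin{proof}
Let $2<\lambda\le3$ and $\epsilon=1-m^2\asymp\sqrt{\lambda-2}$. In this proof, constants depend only on $D$.

\emph{Upper bound.} For $D\ge6$ it follows from monotonicity. For $D\le5$, let $y(p)=\epsilon\varphi(\sqrt\epsilon\,p)$, where $0\le\varphi\le1$ is a fixed smooth bump function. We have $h(a)\le a^2/2-a^3/6$ on $[0,1]$, and $\int y(k*y)\ge\|y\|_2^2-C\|\nabla y\|_2^2$. For $t\le1/\epsilon$, the expression in braces in \eqref{eq:ID} is therefore at most $\epsilon^{3-D/2}(Ct^2-ct^3)$. This is negative at some $t$ independent of $\epsilon$. So $\cI_D(\lambda)\le C\epsilon^{3-D/2}$ for small $\epsilon$.

\emph{Lower bound.} Scale an admissible $y$ so that the supremum in \eqref{eq:ID} is attained at $t=1$. Then
\begin{equation}\label{eq:nehari}
\int\frac{y^2}{1+y}=m^2\int y\,(k*y).
\end{equation}
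As in Lemma \ref{lem:var}(i), the supremum is at least $\Theta/12$, where $\Theta=\int y^3/(1+y)^2$. We must show that $\Theta\ge c\,\epsilon^{(6-D)_+/2}$.

Let $\theta\in(0,1)$ be a small constant, chosen below. Write $y=y_1+y_2$ with $y_1=y\mathbf 1_{y\le\theta}$. Then $\|y_1\|_3^3\le4\Theta$ and $\|y_2\|_1\le4\Theta/\theta^2$. There is nothing to prove if $\Theta$ exceeds a constant, so we may assume that
$$\|k*y\|_\infty\le\|y_1\|_3+\|y_2\|_1\le\theta/8 .$$
The left side of \eqref{eq:nehari} is at least $\|y_1\|_2^2-\|y_1\|_3^3+\frac\theta2\|y_2\|_1$. The right side is at most $m^2\int y_1(k*y_1)+\frac\theta4\|y_2\|_1$. Hence
\begin{equation}\label{eq:energy}
\mathcal E+\frac\theta4\|y_2\|_1\le\|y_1\|_3^3,\qquad\text{where}\quad\mathcal E=\|y_1\|_2^2-m^2\int y_1\,(k*y_1)\ge0 .
\end{equation}
In particular $\|y_1\|_3>0$.

Let $\mathsf g$ be the standard Gaussian density, $f_0=\mathsf g*y_1$ and $f=\mathsf g*f_0$. Since $1-m^2\hat k(\xi)\ge\epsilon+c(|\xi|^2\wedge1)$, Plancherel's identity gives
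$$\|y_1-f\|_2^2+\|\nabla f_0\|_2^2+\epsilon\|f_0\|_2^2\le C\mathcal E .$$
As $|y_1-f|\le\theta$, we get $\|y_1-f\|_3^3\le C\theta\mathcal E$. Choose $\theta$ so that $C\theta\le1/8$. Then \eqref{eq:energy} yields $\|y_1\|_3\le2\|f\|_3$.

If $D\le6$, the Gagliardo--Nirenberg inequality gives $\|f\|_3\le\|f_0\|_3\le C\|\nabla f_0\|_2^{D/6}\|f_0\|_2^{1-D/6}$. If $D>6$, then $2D/(D-2)<3$, and the inequalities of Young and Sobolev give $\|f\|_3\le C\|f_0\|_{2D/(D-2)}\le C\|\nabla f_0\|_2$. In both cases,
$$\|y_1\|_3^2\le C\epsilon^{-(6-D)_+/6}\,\mathcal E\le C\epsilon^{-(6-D)_+/6}\,\|y_1\|_3^3 .$$
Therefore $4\Theta\ge\|y_1\|_3^3\ge c\,\epsilon^{(6-D)_+/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:band}]
By Lemma \ref{lem:limit}, $\Sigma(\lambda)=N^{1-\alpha\cI_D(\lambda)+o(1)}$. Theorem \ref{thm:norm} and \eqref{eq:conc} show that $\|X\|$ and $\lmax(X)$ converge in probability to $\Lambda_D(\alpha)$. For $\lambda>\Lambda_D(\alpha)$, Theorem \ref{thm:LD} gives $\P(\lmax(X)\ge\lambda)=N^{-J(\lambda)+o(1)}$. On this half-line $J$ is continuous, strictly increasing and unbounded. So the large deviation principle follows if left deviations have probability smaller than every power of $N$.

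Fix an integer $q\ge2$ and let $\ell=\lfloor n/(2q)\rfloor$. Let $\mathsf Q$ run over the translates of a cube of side $\ell$, so that $\ell^{-D}\sum_{\mathsf Q}[\mathbf 1_{\mathsf Q}]=1$. The entries of $X-\ell^{-D}\sum_{\mathsf Q}[\mathbf 1_{\mathsf Q}]X[\mathbf 1_{\mathsf Q}]$ are bounded by $DW|X_{ij}|/\ell$. The norm of this matrix is thus at most $DWd\|X\|/\ell=o(\|X\|)$, and
$$\lmax(X)\le\max_{\mathsf Q}\lmax(X|_{\mathsf Q})+o(\|X\|).$$
Each $\mathsf Q$ is contained in one of a bounded number of cubes $\mathsf Q'$ of side $2\ell$, and the matrices $X|_{\mathsf Q'}$ all have the same law. By concentration, $\E\lmax(X|_{\mathsf Q'})\ge\Lambda_D(\alpha)-o(1)$. The torus contains $q$ disjoint such cubes, and they are independent. For $\varepsilon>0$ and $N$ large, we deduce that
$$\P\big(\lmax(X)\le\Lambda_D(\alpha)-\varepsilon\big)\le\big(2e^{-\varepsilon^2d/16}\big)^q .$$
Since $q$ is arbitrary, the large deviation principle is proved. The last two assertions follow from \eqref{eq:edge} and the definition of $\Lambda_D$.
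\end{proof}

\end{document}
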